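\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\HS}{HS}
\DeclareMathOperator{\erf}{erf}

\title{Gapped ground states with small topological entanglement entropy are invertible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider quantum spin systems on $\ZZ^D$, in any dimension $D$. To a state and a length $\ell$ we associate a number $\Delta(\ell)$, computed from entropies of a cube of side $\ell$ and the cubes adjacent to it. In two dimensions it is the larger of the Levin--Wen topological entanglement entropy and a mutual information. We prove that a gapped ground state is \emph{invertible} if $\Delta(\ell)$ is below a constant depending only on $D$, for a single $\ell$ that is large compared to the correlation length. More precisely, the state stacked with its complex conjugate is obtained from a product state by a finite time evolution with an almost local interaction. Hence intrinsic topological order of any kind is visible in local entropies, at every large scale and by a universal amount.
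\end{abstract}

\section{Introduction}

This paper gives a criterion, valid in every dimension, for a gapped ground state $\psi$ to be free of intrinsic topological order. The criterion involves only entropies of bounded regions, and it has to be checked at one length scale. When it holds, we construct an automorphism $\alpha$, generated by an interaction with rapidly decaying tails, such that
\begin{equation}\label{eq.goal}
 \psi\otimes\bar\psi=\phi\circ\alpha ,
\end{equation}
where $\bar\psi$ is the complex conjugate state and $\phi$ is a product state. Thus $\psi$ is invertible in the sense of Kitaev \cite{Kitaev}. We first describe what was known, and why the available arguments stop short of \eqref{eq.goal}.

In one dimension no criterion is needed. De Roeck, Fraas and Carvalho \cite{DFC} proved that every gapped ground state of a finite-range spin chain is short-range entangled (SRE). Their result makes the classification of invertible chains \cite{KSY} applicable to gapped ground states. In higher dimensions there are again classification results and conjectures for invertible states, see \cite{Kubota}, but many gapped ground states are not invertible. Neither the gap nor the area law, recently proved in two dimensions \cite{OpenAI}, tells which ones are. The customary diagnostic is the topological entanglement entropy (TEE) of Kitaev--Preskill and Levin--Wen \cite{KP,LW}. Under suitable assumptions, anyons force a nonzero TEE \cite{KLLRS,Levin}. The inference drawn in practice is stronger: from a small TEE one concludes that there is no topological order at all.

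This inference is understood when the entropic conditions hold exactly. The idea that invertibility should follow from local recoverability goes back to \cite{Kitaev}. The entanglement bootstrap \cite{SKK} derives anyon data from exact entropy identities. From the same identities one obtains commuting parent Hamiltonians \cite{KLRS} and, given a gapped boundary, circuits that map the state to a string-net \cite{KR}. The recent preprint \cite{anyons} classifies a class of two-dimensional states by their anyons up to invertible states, again through exact identities and circuits of constant depth. However, exact identities are not stable under perturbations of the Hamiltonian, and for finite-dimensional spins they exclude chirality \cite{LLMS}. They therefore miss the nontrivial invertible phases expected in the plane.

The obstruction to allowing errors is that they accumulate. Approximate recovery maps \cite{FR} can be assembled into circuits that prepare a state \cite{BK,KKR}, but each gate contributes an error. One then needs errors that vanish as the size of the gates increases, and gates that grow with the volume. This does not produce an automorphism of the infinite system. Nor can one simply round the state to an exact one, since approximate quantum Markov chains need not be close to exact Markov chains \cite{ILW}. To our knowledge, invertibility has not previously been derived from entropic conditions with a fixed nonzero error.

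Our proof has two steps. In the first, we show that a small conditional mutual information lets one enlarge a canonical purification by a local isometry, with an error independent of all Hilbert space dimensions. This uses the interpolation method of \cite{JRSWW,SBT}; see \cite{LFH} for related connections between Markov properties and canonical purifications. The isometries form a circuit that brings every block of $\psi\otimes\bar\psi$ close to a pure state. In the second step we remove the remaining error exactly. We prove that a pure state with decaying correlations is SRE as soon as each of its sites is sufficiently close to a pure state. The proof is a Newton iteration, in the spirit of the stability theorem of \cite{BHM} and of Sopenko's lemma (\cite{Sopenko}, reviewed in \cite[Appendix B]{DFC}). The former needs a small perturbation of a known Hamiltonian, and the latter treats states that differ near one point. Here the errors have positive density, and the iteration makes no use of a Hamiltonian.

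\section{Setup and Main Result}

Each site $x\in\ZZ^D$ carries a Hilbert space $\cH_x$, with $\sup_x\dim\cH_x<\infty$. We write $\cA$ for the quasi-local algebra and $\cA_X$ for the subalgebra supported in $X\subset\ZZ^D$. Distances are measured in the maximum norm, and $B_r(x)=\{y:|y-x|\le r\}$ for real $r\ge0$. A quantity is $O(r^{-\infty})$ if it is $O(r^{-p})$ for every $p$.

\subsection{Interactions and LGAs}

An interaction is a family of self-adjoint elements $\Phi_Z\in\cA_Z$, indexed by finite sets $Z$. We allow each $\Phi_Z$ to depend continuously on a time $t\in[0,1]$. The interaction is \emph{almost local} if, for every $p$,
\[
 \sup_x\sum_{Z\ni x}(1+\diam Z)^p\,\sup_t\norm{\Phi_Z(t)}<\infty .
\]
It then generates a strongly continuous family of automorphisms $\alpha_t$ with $\alpha_0=\mathrm{id}$ and
\[
 \frac{d}{dt}\alpha_t(A)=\alpha_t\Big(\sum_Z i[\Phi_Z(t),A]\Big)
\]
for local $A$, see \cite{NSY}. We call $\alpha_1$ a \emph{locally generated automorphism} (LGA). Running interactions one after another, or backwards, shows that the LGAs form a group.

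\subsection{States}

A state is \emph{SRE} if it equals $\phi\circ\alpha$ for a pure product state $\phi$ and an LGA $\alpha$. A pure state $\psi$ is \emph{invertible} if $\psi\otimes\psi'$ is SRE for some pure state $\psi'$ of a second spin system on $\ZZ^D$. The conjugate state $\bar\psi$ lives on the system with the conjugate spaces $\bar\cH_x$, and is given by $\bar\psi(\bar A)=\overline{\psi(A)}$.

As in \cite{DFC}, a ground state $\psi$ of a time-independent interaction is \emph{gapped} if its GNS Hamiltonian has a one-dimensional kernel and spectrum in $\{0\}\cup[\gamma,\infty)$ for some $\gamma>0$. Such a state is pure.

We measure the correlations of a state $\omega$ by
\[
 \cor_\omega(s,u)=\sup\big|\omega(AA')-\omega(A)\omega(A')\big|,\qquad 0\le s\le u ,
\]
where the supremum is over sites $x$ and over $A\in\cA_{B_s(x)}$, $A'\in\cA_{B_u(x)^c}$ of norm at most one. This quantity is nondecreasing in $s$ and nonincreasing in $u$.

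\subsection{Topological entanglement entropy}

For finite $X$, let $\rho_X$ be the density matrix of $\psi$ on $X$ and let $S(X)=-\Tr\rho_X\log\rho_X$. For disjoint sets we write $S(X|Y)=S(X\cup Y)-S(Y)$ and $I(X:Z|Y)=S(X|Y)-S(X|Y\cup Z)$.

Let $K\subset\ZZ^D$ be a cube with $\ell$ sites per side. The adjacent cubes are $K+\ell v$, with $v\in\{-1,0,1\}^D$ nonzero. For $\sigma\subset\{1,\dots,D\}$, let $N_\sigma(K)$ be the union of those adjacent cubes for which the largest index $i$ with $v_i\ne0$ belongs to $\sigma$. Then $N_\sigma(K)$ and $N_{\sigma^c}(K)$ partition the shell around $K$. We define
\begin{equation}\label{eq.Delta}
 \Delta_\psi(\ell)=\sup_K\ \max_\sigma\ \Big(S\big(K|N_\sigma(K)\big)+S\big(K|N_{\sigma^c}(K)\big)\Big).
\end{equation}
By strong subadditivity, the bracket is nonnegative and bounds $I(K:E|N_\sigma(K))$ for every finite set $E$ outside $K$ and its shell.

For $D=2$ there are two brackets. The choice $\sigma=\emptyset$ gives the mutual information between $K$ and the exterior of the shell, if $\psi$ is pure. For $\sigma=\{1\}$, the shell is divided into the two squares to the left and right of $K$, and the two rows above and below it. This gives the Levin--Wen combination, in the form used in \cite{SKK}. If entropies are sums of local boundary terms and a constant $-\gamma_{\rm top}$ per boundary component, the two brackets equal $0$ and $2\gamma_{\rm top}$.

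\subsection{Main result}

\begin{theorem}\label{thm.main}
For every $D$ there is a constant $\delta_0>0$ with the following property. Let $\psi$ be a gapped ground state of an almost local interaction on $\ZZ^D$. There is a length $\ell_0$, depending only on $D$, the gap and the decay bounds of the interaction, such that if
\[
 \Delta_\psi(\ell)\le\delta_0\qquad\text{for one integer }\ell\ge\ell_0,
\]
then $\psi\otimes\bar\psi$ is SRE. In particular, $\psi$ is invertible.

If $\psi$ is invariant under an on-site unitary action of a compact group $G$, then the product state and all terms of the interaction generating the LGA can be chosen $G$-invariant.
\end{theorem}

\begin{corollary}\label{cor.main}
\begin{enumerate}
\item If a gapped ground state $\psi$ of an almost local interaction is not invertible, then $\liminf_{\ell\to\infty}\Delta_{\psi\circ\alpha}(\ell)\ge\delta_0$ for every LGA $\alpha$.
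\item If $\psi$ is any pure state with $\Delta_\psi(\ell)=O(\ell^{-\infty})$, then $\psi\otimes\bar\psi$ is SRE. No Hamiltonian is needed here.
\end{enumerate}
\end{corollary}

The second step of the proof is the following theorem, which also does not refer to a Hamiltonian.

\begin{theorem}\label{thm.rigid}
For every $D$ and $r_*\ge1$ there is $a_*>0$ with the following property. Let $\omega$ be a pure state such that
\begin{equation}\label{eq.hyp}
 \cor_\omega(r,5r)\le r^{-20D}\quad\text{for all }r\ge r_*,\qquad\text{and}\qquad \cor_\omega(r,5r)=O(r^{-\infty}).
\end{equation}
Suppose there are rank-one projections $P_x\in\cA_{\{x\}}$ with $\omega(1-P_x)\le a_*^2$ for all $x$. Then $\omega=\phi\circ\alpha$, where $\alpha$ is an LGA and $\phi$ is the product state with $\phi(P_x)=1$ for all $x$. If $\omega$ and all $P_x$ are invariant under an on-site action of a compact group, then $\alpha$ can be generated by an interaction with invariant terms.
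\end{theorem}

We add some comments on the scope of these results.

\begin{enumerate}
\item The constant $\delta_0$ does not depend on the gap, the interaction or the on-site dimensions. We assume no translation invariance, no area law and no description of the excitations. Corollary~\ref{cor.main} therefore applies equally to anyonic, fractonic and any other non-invertible order. For a translation invariant state with known gap, the hypothesis of Theorem~\ref{thm.main} is a condition on a single density matrix.

\item Any $\ell_0$ satisfying \eqref{eq.l0} below will do. If correlations in $\psi\otimes\bar\psi$ decay exponentially with length $\xi\geq2$ and a prefactor polynomial in $\xi$ and the size of the support, then $\ell_0=O(\xi\log\xi)$. The value of $\delta_0$ given by our proof is very small, and we have not tried to optimize it.

\item For $D=1$, only the mutual information appears in \eqref{eq.Delta}. The decay of mutual correlations proved in \cite{DFC} shows that it tends to zero for gapped ground states of finite-range interactions. So the hypothesis is automatic there, and \eqref{eq.Delta} is the higher-dimensional form of the key estimate of \cite{DFC}. Our LGAs have superpolynomial tails as in \cite{KSY}, whereas those of \cite{DFC} have exponential tails.

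\item For $D\ge2$ one cannot expect $\psi$ itself to be SRE, because chiral invertible states are believed to have vanishing TEE. The criterion is also not necessary, since even SRE states can have a spurious TEE \cite{ZH}. It suffices, however, to verify it for one gapped representative of the phase.
\end{enumerate}

Sections~\ref{sec.extend} and~\ref{sec.scale} contain the first step of the proof. Section~\ref{sec.global} contains the second step and the conclusion.

\section{Preliminaries and notation}

Outside the appendix, $C$ denotes a constant that depends only on $D$ and may change from line to line. It never depends on Hilbert space dimensions. We write $\Psi=\psi\otimes\bar\psi$.

\subsection{Lieb--Robinson bounds}

Let $g:[0,\infty)\to[0,\infty)$ be nondecreasing and subadditive. Let $\alpha$ be the evolution generated by $\Phi$ over some time interval, and suppose that
\begin{equation}\label{eq.J}
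 J=\int\sup_x\sum_{Z\ni x}|Z|\,e^{g(\diam Z)}\norm{\Phi_Z(t)}\,dt<\infty .
\end{equation}
For $A\in\cA_X$ and $A'\in\cA_Y$, with $X$ finite and disjoint from $Y$, the Lieb--Robinson bound \cite{HK,NS,NSY} states that
\begin{equation}\label{eq.LR}
 \norm{[\alpha^{\pm1}(A),A']}\le2|X|\,(e^{2J}-1)\,e^{-g(\dist(X,Y))}\norm A\norm{A'} .
\end{equation}
This form follows from the usual series over chains of overlapping sets joining $X$ to $Y$, because $\sum g(\diam Z)\ge g(\dist(X,Y))$ along each chain.

\begin{lemma}\label{lem.transport}
For such $\alpha$, any state $\omega$ and $0\le m\le(u-s)/2$,
\[
 \cor_{\omega\circ\alpha}(s,u)\le\cor_\omega(s+m,u-m)+C(1+u)^De^{2J-g(m)} .
\]
\end{lemma}

\begin{proof}
Take $A,A'$ as in the definition of $\cor(s,u)$. Replace $\alpha(A)$ by its tracial conditional expectation onto $\cA_{B_{s+m}(x)}$, and $\alpha(A')$ by its tracial conditional expectation onto $\cA_{B_{u-m}(x)^c}$. These expectations are averages over conjugations by unitaries $U$ in the complementary regions. The errors are thus at most $\sup_U\norm{[\alpha(A),U]}$ and $\sup_U\norm{[\alpha^{-1}(U),A']}$. By \eqref{eq.LR}, both are bounded by $2|B_u(x)|e^{2J-g(m)}$.
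\end{proof}

\subsection{Decay of correlations}

The next lemma is the clustering theorem of \cite{HK,NS}. Appendix~\ref{app.cluster} gives the proof for almost local interactions.

\begin{lemma}\label{lem.cluster}
A gapped ground state $\omega$ of an almost local interaction satisfies $\cor_\omega(r,2r)=O(r^{-\infty})$. The bounds depend only on $D$, the gap and the decay bounds of the interaction.
\end{lemma}

In a pure state with weak correlations, the outcome of a local measurement can be produced by a local unitary.

\begin{lemma}\label{lem.uhlmann}
Let $\omega$ be a pure state with GNS vector $\Omega$, let $E\in\cA_{B_s(x)}$ be a projection, and let $u\ge s$. There is a unitary $U\in\cA_{B_u(x)}$ such that
\[
 \big\lVert E\Omega-\norm{E\Omega}\,U\Omega\big\rVert\le\cor_\omega(s,u)^{1/2}.
\]
\end{lemma}

\begin{proof}
We may assume $p=\omega(E)>0$. The GNS space factorizes as $\cH_{B_u(x)}\otimes\cH'$, and by purity $\cA_{B_u(x)^c}$ acts irreducibly on $\cH'$. By the Kaplansky density theorem, the density matrices on $\cH'$ of the unit vectors $\Omega$ and $p^{-1/2}E\Omega$ differ in trace norm by at most $\cor_\omega(s,u)/p$. Uhlmann's theorem and the Fuchs--van de Graaf inequality (see \cite[Appendix A]{DFC}) give a unitary $U$ on the first factor with $\norm{p^{-1/2}E\Omega-U\Omega}^2\le\cor_\omega(s,u)/p$.
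\end{proof}

\subsection{Entropies and canonical purifications}

We use strong subadditivity \cite{LR} in its two forms. For disjoint systems,
\begin{equation}\label{eq.SSA}
 S(X|Y\cup Z)\le S(X|Y),\qquad S(X|Y)+S(X|Z)\ge0 .
\end{equation}
We also use Pinsker's inequality $\norm{\rho_{X\cup Y}-\rho_X\otimes\rho_Y}_1^2\le2I(X:Y)$.

For finite-dimensional $\cH$, we identify $\cH\otimes\bar\cH$ with the space $\HS(\cH)$ of operators on $\cH$, equipped with the Hilbert--Schmidt norm $\norm\cdot_2$. The operator $A\otimes\bar A'$ acts by $\xi\mapsto A\xi A'^*$. The \emph{canonical purification} of a density matrix $\rho$ is the unit vector $\rho^{1/2}$. Its two marginals are $\rho$ and $\bar\rho$.

\section{Extending canonical purifications}\label{sec.extend}

Let $\rho=\rho_{123}$ be an invertible density matrix on three finite-dimensional systems, of which the first two may be trivial. For real $t$, define $V_t:\HS(\cH_2)\to\HS(\cH_{23})$ by
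\begin{equation}\label{eq.V}
 V_t\,\xi=\rho_{23}^{\frac12+it}\rho_2^{-\frac12-it}\,(\xi\otimes1_3)\,\rho_2^{it}\rho_{23}^{-it}.
\end{equation}
The last two factors are unitary and $\Tr_3\rho_{23}=\rho_2$, so $V_t$ is an isometry. It is a rotated form of Petz's recovery isometry \cite{Petz,JRSWW}, and it depends only on $\rho_{23}$. Let $\mu$ be the probability measure $\mu(dt)=\pi\,dt/(\cosh2\pi t+1)$ on the real line.

\begin{proposition}\label{prop.extend}
With the identity acting on $\HS(\cH_1)$,
\[
 \int\big\lVert(\mathrm{id}\otimes V_t)\,\rho_{12}^{1/2}-\rho_{123}^{1/2}\big\rVert_2^2\,\mu(dt)\le2\,I(1:3|2).
\]
\end{proposition}

\begin{proof}
For complex $z$, put
\[
 T_z=\rho_{23}^{z}\rho_2^{-z}\rho_{12}^{z},\qquad w(z)=1-\operatorname{Re}\Tr\big(\rho^{1-z}T_z\big).
\]
The function $w$ is harmonic in the plane and bounded on the strip $0\le\operatorname{Re}z\le\frac12$. It vanishes at $0$, and its derivative there along the real axis is
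\[
 \Tr\rho\,(\log\rho-\log\rho_{23}+\log\rho_2-\log\rho_{12})=I(1:3|2).
\]
The operator $T_{it}$ is unitary, and $\norm{T_{1/2+it}}_2=1$ by the computation that shows $V_t$ is an isometry. Expanding the squares gives
\begin{equation}\label{eq.boundary}
 2w(it)=\norm{\rho^{1/2+it}-\rho^{1/2}T_{it}}_2^2,\qquad
 2w(\tfrac12+it)=\norm{T_{1/2+it}-\rho^{1/2+it}}_2^2 .
\end{equation}
In particular, $w\ge0$ on the boundary of the strip. For $0<\theta<\frac12$, the Poisson formula for the strip gives
\begin{align*}
 w(\theta)&=\sin(2\pi\theta)\int\Big(\frac{w(it)}{\cosh2\pi t-\cos2\pi\theta}+\frac{w(\frac12+it)}{\cosh2\pi t+\cos2\pi\theta}\Big)dt\\
 &\ge\frac{\sin2\pi\theta}{\pi}\int\big(w(it)+w(\tfrac12+it)\big)\,\mu(dt).
\end{align*}
Dividing by $\theta$ and letting $\theta\to0$, we obtain
\begin{equation}\label{eq.average}
 \int\big(w(it)+w(\tfrac12+it)\big)\,\mu(dt)\le\tfrac12I(1:3|2).
\end{equation}
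Now we combine the two boundary lines. From the definitions,
$(\mathrm{id}\otimes V_t)\rho_{12}^{1/2}=T_{1/2+it}T_{it}^*$.
Since $T_{it}$ is unitary, \eqref{eq.boundary} implies
\[
 \norm{T_{1/2+it}T_{it}^*-\rho^{1/2}}_2=\norm{T_{1/2+it}-\rho^{1/2}T_{it}}_2\le\sqrt{2w(\tfrac12+it)}+\sqrt{2w(it)} .
\]
The square of the right side is at most $4\big(w(it)+w(\frac12+it)\big)$, and \eqref{eq.average} finishes the proof.
\end{proof}

The two vectors compared in Proposition~\ref{prop.extend} do not depend on $t$. This will allow us to choose $t$ separately for each gate of a circuit.

\section{Disentangling at one scale}\label{sec.sc}\label{sec.scale}

Fix $\ell$ and tile the lattice by the blocks $\ell x+\{0,\dots,\ell-1\}^D$, $x\in\ZZ^D$. In this section we regard each block as a single site $x$, and we measure distances in this coarse lattice.

In the doubled system, the site $x$ carries the space $\HS(\cH_x)$. Let $e_x\in\HS(\cH_x)$ be the normalized identity operator, $P_x$ the projection onto $e_x$, and $Q_x=1-P_x$. Let $\phi$ be the product state defined by the vectors $e_x$. It is also a product over the original sites, and it is invariant under every doubled on-site symmetry.

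A \emph{layer} is the conjugation by a product of unitaries, called gates, which have disjoint supports, each contained in a ball of radius one. A composition of $4^D$ layers, and also its inverse, enlarges supports by at most
\[
 R=2\cdot4^D .
\]

\begin{proposition}\label{prop.circuit}
Let $\psi$ be any state and let $\delta>\Delta_\psi(\ell)$. There is a composition $\beta$ of $4^D$ layers on the doubled system such that
\[
 \Psi\big(\beta^{-1}(Q_y)\big)\le C\sqrt\delta\qquad\text{for all }y .
\]
If $\psi$ is $G$-invariant, the gates can be chosen $G$-invariant.
\end{proposition}

\subsection{Ordering the blocks}

Give the site $x$ the colour $\col(x)=\sum_{i=1}^D2^{i-1}(x_i\bmod2)$. Sites at distance one have different colours. Let $N_x^-$ and $N_x^+$ be the sets of sites at distance one from $x$ that have smaller and larger colour, respectively. A neighbour $x+v$ has smaller colour exactly when $x_i$ is odd, where $i$ is the largest index with $v_i\ne0$. Hence $N_x^-$ and $N_x^+$ form one of the partitions in \eqref{eq.Delta}, and
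\begin{equation}\label{eq.test}
 S(x|N_x^-)+S(x|N_x^+)\le\delta .
\end{equation}

List the $4^D$ residue classes of $\ZZ^D$ modulo $4$ in order of nondecreasing colour. Order the sites by their class, and lexicographically within each class. Denote this order by $\prec$, and write $\Lambda_{\prec x}=\{x'\in\Lambda:x'\prec x\}$.

Call a finite set $\Lambda$ \emph{closed} if $N_x^-\subset\Lambda$ for all $x\in\Lambda$. In that case, for $x\in\Lambda$, the set $\Lambda_{\prec x}$ contains $N_x^-$ and is disjoint from $N_x^+$. By \eqref{eq.SSA} and \eqref{eq.test},
\begin{equation}\label{eq.CMI}
 I\big(x:\Lambda_{\prec x}\setminus N_x^-\,\big|\,N_x^-\big)=S(x|N_x^-)-S(x|\Lambda_{\prec x})\le\delta .
\end{equation}
Every finite set has a smallest closed superset, its closure. It lies within distance $2^D$ of the set, since the colour drops with each step to an earlier neighbour. For a site $y$, let $Z(y)$ be the closure of $B_R(y)$, and let $\Lambda(y)$ be the closure of the $R$-neighbourhood of $Z(y)$. These sets lie in a ball of radius $C$ around $y$. So they have at most $C$ elements, and each site belongs to at most $C$ of the sets $\Lambda(y)$.

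\subsection{Proof of Proposition~\ref{prop.circuit}}

We first reduce to the case where all $\rho_X$ are invertible. Apply a depolarizing channel of strength $\varepsilon$ to every site. This makes the marginals invertible and preserves $G$-invariance. The dimensions of the blocks are bounded, so as $\varepsilon\to0$ the marginals on balls of radius $R$, and their entropies, converge uniformly in the position. For small $\varepsilon$ the hypothesis thus persists, and the expectation of any contraction supported in such a ball of the doubled system changes by at most $\sqrt\delta$. We may therefore replace $\psi$ by the depolarized state.

\medskip\noindent\textbf{The gates.}
For a site $x$, let $V_{x,t}$ be the isometry \eqref{eq.V} with system $2$ equal to $N_x^-$ and system $3$ equal to $\{x\}$. For $y$ with $x\in\Lambda(y)$, write $\Lambda=\Lambda(y)$ and put
\[
 \varepsilon_{x,y}(t)=\big\lVert(\mathrm{id}\otimes V_{x,t})\,\rho_{\Lambda_{\prec x}}^{1/2}-\rho_{\Lambda_{\prec x}\cup\{x\}}^{1/2}\big\rVert_2 .
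\]
Proposition~\ref{prop.extend} and \eqref{eq.CMI} give $\int\varepsilon_{x,y}(t)^2\mu(dt)\le2\delta$. At most $C$ values of $y$ occur. Summing over them, we find a single $t_x$ such that $\varepsilon_{x,y}(t_x)\le C\sqrt\delta$ for all of these $y$.

Choose a unitary $U_x$ on the doubled sites $N_x^-\cup\{x\}$ such that
\[
 U_x(\xi\otimes e_x)=V_{x,t_x}\xi\qquad\text{for all }\xi\in\HS(\cH_{N_x^-}).
\]
If $\psi$ is $G$-invariant, then $\xi\otimes e_x\mapsto V_{x,t_x}\xi$ is a unitary intertwiner between two subrepresentations of a finite-dimensional representation of $G$. Their orthogonal complements are then equivalent, so $U_x$ can be chosen $G$-invariant.

Gates in the same residue class have disjoint supports. Let $\beta_j$ be the layer $A\mapsto U^*AU$, where $U$ is the product of the gates in the $j$-th class. Put $\beta=\beta_1\circ\dots\circ\beta_{4^D}$.

\medskip\noindent\textbf{The circuit prepares canonical purifications.}
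Fix $y$, and write $Z=Z(y)$ and $\Lambda=\Lambda(y)$. Let $U_\Lambda$ be the product of the gates $U_x$, $x\in\Lambda$, applied in the order $\prec$. It is supported in $\Lambda$, because $\Lambda$ is closed. Up to an error $\varepsilon_{x,y}(t_x)$, the gate $U_x$ maps $\rho_{\Lambda_{\prec x}}^{1/2}\otimes e_x$ to $\rho_{\Lambda_{\prec x}\cup\{x\}}^{1/2}$. Adding the errors gives
\begin{equation}\label{eq.patch}
 \Big\lVert U_\Lambda\bigotimes_{x\in\Lambda}e_x-\rho_\Lambda^{1/2}\Big\rVert_2\le C\sqrt\delta .
\end{equation}

\medskip\noindent\textbf{The two copies decouple in the interior.}
Consider the vector $\rho_\Lambda^{1/2}$, and denote the conjugate copy of $\Lambda$ by $\bar\Lambda$. In this state, the chain rule gives
\[
 I(Z:\bar\Lambda)=\sum_{x\in Z}\Big(S(x|Z_{\prec x})-S(x|Z_{\prec x}\cup\bar\Lambda)\Big).
\]
For $x\in Z$ we have $N_x^-\subset Z_{\prec x}$, while $N_x^+$ lies in $\Lambda$ and is disjoint from $Z_{\prec x}$. By \eqref{eq.SSA}, each summand is at most $S(x|N_x^-)+S(x|N_x^+)\le\delta$. By Pinsker's inequality, the marginal of $\rho_\Lambda^{1/2}$ on $Z\cup\bar Z$ is then within $C\sqrt\delta$ of $\rho_Z\otimes\bar\rho_Z$ in trace norm.

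If $A$ is supported on the doubled sites $Z$, then $\beta(A)=U_\Lambda^*AU_\Lambda$, because $\Lambda$ contains all gates in the light cone of $Z$. Together with \eqref{eq.patch}, this shows that
\[
 |\phi(\beta(A))-\Psi(A)|\le C\sqrt\delta\,\norm A .
\]
Take $A=\beta^{-1}(Q_y)$, which is supported in $B_R(y)\subset Z$. Since $\phi(Q_y)=0$, the proposition follows.\qed

\section{Global disentangling}\label{sec.global}

We now prove Theorem~\ref{thm.rigid}. As before, we write $Q_x=1-P_x$. We also put $P_X=\prod_{x\in X}P_x$ for finite $X$, and
\[
 a(\omega)=\sup_x\omega(Q_x)^{1/2}.
\]
We think of $x$ as excited when $Q_x=1$. If $a(\omega)$ is small and correlations decay, excitations occur in small isolated clusters. Purity implies that each cluster is created coherently by a local operator. All clusters can then be removed simultaneously, to first order.

\subsection{The one-step construction}

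\begin{proposition}\label{prop.step}
Let $\omega$ be pure and $r\ge1$. Put $a=a(\omega)$ and $\varepsilon=\max\{\cor_\omega(r,6r),\cor_\omega(0,r/2)\}$. There are self-adjoint $h_x\in\cA_{B_{6r}(x)}$ with $\norm{h_x}\le2a$ such that the time-one evolution $\tau$ of the interaction $(h_x)_x$ satisfies
\begin{equation}\label{eq.step}
 a(\omega\circ\tau)\le Cr^{2D}\big(a^2+\sqrt\varepsilon\big).
\end{equation}
If $\omega$ and all $P_x$ are $G$-invariant, the $h_x$ can be chosen $G$-invariant.
\end{proposition}

\begin{proof}
Let $\Omega$ be the GNS vector of $\omega$, and let $<$ be the lexicographic order. The projection
\[
 E_x=Q_x\prod_{x'\in B_r(x),\ x'<x}P_{x'}
\]
tests whether $x$ is the first excited site of $B_r(x)$. It satisfies $\norm{E_x\Omega}\le a$. Lemma~\ref{lem.uhlmann} gives a unitary $U_x\in\cA_{B_{6r}(x)}$ with $\big\lVert E_x\Omega-\norm{E_x\Omega}U_x\Omega\big\rVert\le\sqrt\varepsilon$. Define
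\[
 c_x=\norm{E_x\Omega}\,U_x\,P_{B_{6r}(x)} .
\]
Since $1-P_X\le\sum_{x'\in X}Q_{x'}$, we have $\norm{(1-P_X)\Omega}\le a|X|^{1/2}$. Hence
\begin{equation}\label{eq.c}
 \norm{c_x}\le a,\qquad c_xQ_y=0\quad\text{for }y\in B_{6r}(x),\qquad \norm{(c_x-E_x)\Omega}\le\sqrt\varepsilon+Cr^{D/2}a^2 .
\end{equation}
In the symmetric case we replace $c_x$ by its average over $G$. This preserves \eqref{eq.c}, because $\Omega$, $E_x$ and $Q_y$ are invariant.

Put $h_x=-i(c_x-c_x^*)$ and $L(A)=\sum_xi[h_x,A]$. Fix a site $y$. Only $x\in B_{6r}(y)$ contribute to $L(Q_y)$, and by \eqref{eq.c},
\[
 L(Q_y)=-\sum_{x\in B_{6r}(y)}\big(Q_yc_x+c_x^*Q_y\big).
\]
Each of these terms fails to commute with at most $Cr^D$ of the $h_{x'}$. So $\norm{L^2(Q_y)}\le Cr^{2D}a^2$, and Taylor's formula gives
\[
 \norm{\tau(Q_y)-Q_y-L(Q_y)}\le Cr^{2D}a^2 .
\]
We apply this to $\Omega$. Using $\norm{c_x^*Q_y\Omega}\le a^2$ and the last bound in \eqref{eq.c}, we find
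\begin{equation}\label{eq.first-order}
 \norm{\tau(Q_y)\Omega}\le\norm{F_y\Omega}+Cr^{2D}\big(a^2+\sqrt\varepsilon\big),\qquad
 F_y=Q_y\Big(1-\sum_{x\in B_{6r}(y)}E_x\Big).
\end{equation}

It remains to estimate $F_y\Omega$. The operator $F_y$ is a function of the commuting projections $Q_{x}$, $x\in B_{7r}(y)$, and $\norm{F_y}\le Cr^D$. It vanishes when $y$ is not excited. Suppose that $y$ is excited and that no site of the annulus $Y=B_{7r}(y)\setminus B_{r/2}(y)$ is excited. Then all excited sites of $B_{7r}(y)$ are within distance $r$ of each other. The first of them has $E_x=1$, and all other $E_x$ in the sum vanish. So $F_y$ vanishes in this case as well. Therefore $F_y=F_yQ_y(1-P_Y)$, and
\[
 \norm{F_y\Omega}^2\le Cr^{2D}\,\omega\big(Q_y(1-P_Y)\big)\le Cr^{2D}\big(\omega(Q_y)\,\omega(1-P_Y)+\varepsilon\big)\le Cr^{2D}\big(r^Da^4+\varepsilon\big).
\]
Since $\tau(Q_y)$ is a projection, $\omega(\tau(Q_y))^{1/2}=\norm{\tau(Q_y)\Omega}$. Inserting the last estimate into \eqref{eq.first-order} proves \eqref{eq.step}.
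\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem~\ref{thm.rigid}]
Let $r_0\ge12r_*$ be large, in a way that depends only on $D$ and is specified below. Put
\[
 r_{n+1}=r_n^{3/2},\qquad a_*=r_0^{-5D}.
\]
Starting from $\omega_0=\omega$, apply Proposition~\ref{prop.step} to $\omega_n$ with $r=r_n$. Call the resulting automorphism $\tau_n$, and put $\omega_{n+1}=\omega_n\circ\tau_n$. These states are pure, and they are invariant in the symmetric case. Let $a_n$ and $\varepsilon_n$ be the quantities $a$ and $\varepsilon$ at step $n$.

\medskip\noindent\textbf{Convergence.}
We prove by induction that
\begin{equation}\label{eq.induction}
 a_n\le r_n^{-5D}.
\end{equation}
For $n=0$ this is the assumption. Suppose it holds for all indices up to $n$. If $n\ge1$, the automorphism $\tau_0\circ\dots\circ\tau_{n-1}$ is generated by running the first $n$ interactions in succession. Their terms have diameter at most $12r_{n-1}$. With $g(d)=d/r_{n-1}$, the constant \eqref{eq.J} satisfies
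\[
 J\le C\sum_{j<n}r_j^{2D}a_j\le C\sum_{j\ge0}r_j^{-3D}\le1
\]
if $r_0$ is large. Apply Lemma~\ref{lem.transport} with $m=r_n/12$, and note that $r_n/r_{n-1}=r_n^{1/3}$. Using the monotonicity of $\cor_\omega$, we get
\[
 \varepsilon_n\le\max\Big\{\cor_\omega\big(\tfrac{13}{12}r_n,\tfrac{65}{12}r_n\big),\ \cor_\omega\big(\tfrac1{12}r_n,\tfrac5{12}r_n\big)\Big\}+Cr_n^De^{-r_n^{1/3}/12}.
\]
For $n=0$ the same bound holds by monotonicity alone. By \eqref{eq.hyp},
\begin{equation}\label{eq.eps}
 \varepsilon_n\le Cr_n^{-20D}\qquad\text{and}\qquad\varepsilon_n=O(r_n^{-\infty}).
\end{equation}
Now \eqref{eq.step} gives $a_{n+1}\le Cr_n^{-8D}$. If $r_0$ is large, this is at most $r_n^{-15D/2}=r_{n+1}^{-5D}$, which closes the induction.

\medskip\noindent\textbf{Rapid decay.}
Suppose that $a_n=O(r_n^{-q})$ for some $q\ge5D$. Then \eqref{eq.step} and \eqref{eq.eps} give
\[
 a_{n+1}=O\big(r_n^{2D-2q}\big)=O\big(r_{n+1}^{-4(q-D)/3}\big).
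\]
The new exponent is at least $q+D/3$. Starting from \eqref{eq.induction} and repeating this argument, we conclude that $a_n=O(r_n^{-\infty})$.

\medskip\noindent\textbf{The limiting automorphism.}
Run the $n$-th interaction during the time interval $[1-2^{-n},1-2^{-n-1}]$. To do so, multiply it by a nonnegative continuous function of time that is supported in this interval, has integral one, and is bounded by $2^{n+2}$. The resulting time-dependent interaction is almost local, because $\sum_n2^na_nr_n^p<\infty$ for every $p$. Its evolution $\alpha_t$ equals $\tau_0\circ\dots\circ\tau_{n-1}$ at time $1-2^{-n}$. By strong continuity,
\[
 \omega\big(\alpha_1(Q_y)\big)=\lim_{n\to\infty}\omega_n(Q_y)=0
\]
for every $y$. Hence $\omega\circ\alpha_1=\phi$, and $\alpha=\alpha_1^{-1}$ is the required LGA. In the symmetric case all terms of its generator are invariant.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.main} and Corollary~\ref{cor.main}}

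Put $r_*=5R+5$, and let $a_*$ be given by Theorem~\ref{thm.rigid}. Choose $\delta_0>0$ such that $C\sqrt{2\delta_0}\le a_*^2$, with the constant $C$ of Proposition~\ref{prop.circuit}. These choices depend only on $D$.

\begin{proposition}\label{prop.final}
Let $\psi$ be a pure state with $\cor_\Psi(s,4s)=O(s^{-\infty})$. Let $\ell_0$ be such that
\begin{equation}\label{eq.l0}
 \cor_\Psi(s,4s)\le s^{-20D}\qquad\text{for all }s\ge\ell_0 .
\end{equation}
If $\Delta_\psi(\ell)\le\delta_0$ for one integer $\ell\ge\ell_0$, then the conclusions of Theorem~\ref{thm.main} hold.
\end{proposition}

\begin{proof}
Let $\beta$ be the circuit of Proposition~\ref{prop.circuit} with $\delta=2\delta_0$. Consider the pure state $\omega=\Psi\circ\beta^{-1}$ on the coarse lattice of blocks. It satisfies $\omega(Q_y)\le a_*^2$ for all $y$.

Since $\beta^{-1}$ enlarges supports by at most $R$ blocks, we have for $r\ge r_*$
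\[
 \cor_\omega(r,5r)\le\cor_\Psi\big((r+R+1)\ell,\,(5r-R-1)\ell\big)\le\cor_\Psi(s,4s),\qquad s=(r+R+1)\ell .
\]
Here distances are measured in blocks on the left and in original sites on the right. As $s\ge\max\{r,\ell_0\}$, both conditions in \eqref{eq.hyp} hold. Theorem~\ref{thm.rigid} gives $\omega=\phi\circ\alpha$, that is,
\[
 \Psi=\phi\circ\alpha\circ\beta .
\]
An LGA of the coarse lattice is an LGA of the original lattice. Each layer of $\beta$ is an LGA as well: write each gate as $e^{ih}$ with $\norm h\le\pi$, where $h$ is a function of the gate and hence invariant if the gate is. Finally, $\phi$ is an invariant pure product state over the original sites.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
If $\psi$ is a gapped ground state of $\Phi$, then $\Psi$ is a gapped ground state of $\Phi\otimes1+1\otimes\bar\Phi$, with the same gap. Lemma~\ref{lem.cluster} gives $\cor_\Psi(s,2s)=O(s^{-\infty})$, so Proposition~\ref{prop.final} applies.
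\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.main}]
For item 1, put $\Psi'=\Psi\circ(\alpha\otimes\bar\alpha)$, which is the double of $\psi\circ\alpha$. Apply Lemma~\ref{lem.transport} with $m=s/4$ and $g(d)=p\log(1+d)$, for arbitrary $p$. Together with Lemma~\ref{lem.cluster}, it gives $\cor_{\Psi'}(s,4s)=O(s^{-\infty})$. If $\Delta_{\psi\circ\alpha}(\ell)\le\delta_0$ for arbitrarily large $\ell$, then $\Psi'$ is SRE by Proposition~\ref{prop.final}. So $\Psi$ is SRE and $\psi$ is invertible, a contradiction.

For item 2, let $s\ge1$ and $n=\lfloor s\rfloor$. The ball $K=B_s(x)$ is a cube of side $2n+1$, and its shell lies in $B_{3n+1}(x)\subset B_{4s}(x)$. Taking $\sigma=\emptyset$ in \eqref{eq.Delta} shows that $I(K:E)\le\Delta_\psi(2n+1)$ for every finite $E\subset B_{4s}(x)^c$. Pinsker's inequality, applied to both copies, gives
\[
 \cor_\Psi(s,4s)\le2\sqrt{2\Delta_\psi(2n+1)}=O(s^{-\infty}).
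\]
Since $\Delta_\psi(\ell)\le\delta_0$ for all large $\ell$, Proposition~\ref{prop.final} applies again.
\end{proof}

\appendix

\section{Clustering for almost local interactions}\label{app.cluster}

\begin{proof}[Proof of Lemma~\ref{lem.cluster}]
The argument is that of \cite{HK,NS}. Here constants may depend on the interaction and the gap $\gamma$.

The function $k(d)=\sup_x\sum_{Z\ni x,\ \diam Z=d}|Z|\,\norm{\Phi_Z}$ is $O(d^{-\infty})$. Choose numbers $d_p\ge1$ with $d_{p+1}\ge2d_p$ and $k(d)\le(1+d)^{-p-2}$ for $d\ge d_p$. Put
\[
 g(d)=\sum_{p\ge1}\log(1+d/d_p).
\]
This function is increasing and subadditive, and $g(d)/\log d\to\infty$. For $d_p\le d<d_{p+1}$ we have $g(d)\le p\log(1+d)+2$. Hence $v=1+2\sum_de^{g(d)}k(d)$ is finite.

Let $A\in\cA_{B_r(x)}$ and $A'\in\cA_{B_{2r}(x)^c}$ have norm at most one. Subtracting a constant from $A'$, which at most doubles its norm, we may assume $\omega(A')=0$. By \eqref{eq.LR}, the dynamics $\alpha_t$ satisfies, for $r\geq1$,
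\[
 \norm{[A,\alpha_t(A')]}\le Cr^D(e^{v|t|}-1)e^{-g(r)} .
\]
Let $H$ and $\Omega$ be the GNS Hamiltonian and vector. For $\kappa>0$, the spectral theorem gives
\[
 \frac1{\pi i}\int e^{-\kappa^2t^2/2}\,\omega\big([A,\alpha_t(A')]\big)\frac{dt}t
 =\big\langle A^*\Omega,f(H)A'\Omega\big\rangle+\big\langle A'^*\Omega,f(H)A\Omega\big\rangle ,
\]
where $f(\lambda)=\erf\big(\lambda/(\sqrt2\kappa)\big)$. The vectors $A'\Omega$ and $A'^*\Omega$ are orthogonal to $\Omega$, and $|f(\lambda)-1|\le e^{-\gamma^2/2\kappa^2}$ for $\lambda\ge\gamma$. So the right side differs from $2\omega(AA')$ by at most $Ce^{-\gamma^2/2\kappa^2}$. The left side is at most $Cr^De^{-g(r)}\kappa^{-1}e^{v^2/2\kappa^2}$ in absolute value. With $\kappa^2=v^2/g(r)$ we obtain
\[
 \cor_\omega(r,2r)\le Cr^Dg(r)^{1/2}e^{-g(r)/2}+Ce^{-\gamma^2g(r)/2v^2}=O(r^{-\infty}).\qedhere
\]
\end{proof}

\begin{thebibliography}{99}\small

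\bibitem{BK} F.~G.~S.~L. Brand\~ao and M.~J. Kastoryano. Finite correlation length implies efficient preparation of quantum thermal states. \emph{Commun. Math. Phys.} 365, 1 (2019).

\bibitem{BHM} S.~Bravyi, M.~B. Hastings and S.~Michalakis. Topological quantum order: stability under local perturbations. \emph{J. Math. Phys.} 51, 093512 (2010).

\bibitem{DFC} W.~De Roeck, M.~Fraas and B.~de O.~Carvalho. Pure gapped ground states of spin chains are short-range entangled. arXiv:2511.14699.

\bibitem{FR} O.~Fawzi and R.~Renner. Quantum conditional mutual information and approximate Markov chains. \emph{Commun. Math. Phys.} 340, 575 (2015).

\bibitem{HK} M.~B. Hastings and T.~Koma. Spectral gap and exponential decay of correlations. \emph{Commun. Math. Phys.} 265, 781 (2006).

\bibitem{ILW} B.~Ibinson, N.~Linden and A.~Winter. Robustness of quantum Markov chains. \emph{Commun. Math. Phys.} 277, 289 (2008).

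\bibitem{JRSWW} M.~Junge, R.~Renner, D.~Sutter, M.~M. Wilde and A.~Winter. Universal recovery maps and approximate sufficiency of quantum relative entropy. \emph{Ann. Henri Poincar\'e} 19, 2955 (2018).

\bibitem{KSY} A.~Kapustin, N.~Sopenko and B.~Yang. A classification of invertible phases of bosonic quantum lattice systems in one dimension. \emph{J. Math. Phys.} 62, 081901 (2021).

\bibitem{KKR} H.-S. Kim, I.~H. Kim and D.~Ranard. Learning state preparation circuits for quantum phases of matter. arXiv:2410.23544.

\bibitem{KLLRS} I.~H. Kim, M.~Levin, T.-C. Lin, D.~Ranard and B.~Shi. Universal lower bound on topological entanglement entropy. \emph{Phys. Rev. Lett.} 131, 166601 (2023).

\bibitem{KLRS} I.~H. Kim, T.-C. Lin, D.~Ranard and B.~Shi. Strict area law implies commuting parent Hamiltonian. arXiv:2404.05867.

\bibitem{KR} I.~H. Kim and D.~Ranard. Classifying 2D topological phases: mapping ground states to string-nets. arXiv:2405.17379.

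\bibitem{Kitaev} A.~Kitaev. On the classification of short-range entangled states. Lecture at the Simons Center for Geometry and Physics (2013).

\bibitem{KP} A.~Kitaev and J.~Preskill. Topological entanglement entropy. \emph{Phys. Rev. Lett.} 96, 110404 (2006).

\bibitem{Kubota} Y.~Kubota. Stable homotopy theory of invertible gapped quantum spin systems I: Kitaev's $\Omega$-spectrum. arXiv:2503.12618.

\bibitem{Levin} M.~Levin. Physical proof of the topological entanglement entropy inequality. \emph{Phys. Rev. B} 110, 165154 (2024).

\bibitem{LW} M.~Levin and X.-G. Wen. Detecting topological order in a ground state wave function. \emph{Phys. Rev. Lett.} 96, 110405 (2006).

\bibitem{LLMS} X.~Li, T.-C. Lin, J.~McGreevy and B.~Shi. Strict area law entanglement versus chirality. arXiv:2408.10306.

\bibitem{LFH} Z.~Li, R.~Firanko and T.~H. Hsieh. A unified framework for locally stable phases. arXiv:2605.00088.

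\bibitem{LR} E.~H. Lieb and M.~B. Ruskai. Proof of the strong subadditivity of quantum-mechanical entropy. \emph{J. Math. Phys.} 14, 1938 (1973).

\bibitem{NS} B.~Nachtergaele and R.~Sims. Lieb--Robinson bounds and the exponential clustering theorem. \emph{Commun. Math. Phys.} 265, 119 (2006).

\bibitem{NSY} B.~Nachtergaele, R.~Sims and A.~Young. Quasi-locality bounds for quantum lattice systems. I. \emph{J. Math. Phys.} 60, 061101 (2019).

\bibitem{OpenAI} OpenAI. A two-dimensional area law from a global spectral gap. Preprint, github.com/openai/math (2026).

\bibitem{Petz} D.~Petz. Sufficient subalgebras and the relative entropy of states of a von Neumann algebra. \emph{Commun. Math. Phys.} 105, 123 (1986).

\bibitem{SKK} B.~Shi, K.~Kato and I.~H. Kim. Fusion rules from entanglement. \emph{Ann. Phys.} 418, 168164 (2020).

\bibitem{Sopenko} N.~Sopenko. Chiral topologically ordered states on a lattice from vertex operator algebras. arXiv:2301.08697.

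\bibitem{SBT} D.~Sutter, M.~Berta and M.~Tomamichel. Multivariate trace inequalities. \emph{Commun. Math. Phys.} 352, 37 (2017).

\bibitem{anyons} Why 2D topological phases are classified by anyons, up to invertible states. arXiv:2612.49215.

\bibitem{ZH} L.~Zou and J.~Haah. Spurious long-range entanglement and replica correlation length. \emph{Phys. Rev. B} 94, 075151 (2016).

\end{thebibliography}

\end{document}
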